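\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\ap}{\mathfrak{a}^+}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ad}{Ad}

\title{Tameness of locally symmetric manifolds of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Marden's Tameness Conjecture for irreducible symmetric spaces of rank at least three. A quotient manifold which has positive injectivity radius, or whose group lies in a lattice, is the interior of a compact manifold if and only if it has finite homotopy type. No Anosov or regularity condition is imposed. For positive injectivity radius, we obtain the same conclusion for quotients of the Cayley hyperbolic plane, and for pinched negatively curved manifolds of dimension $n\geq 6$ with critical exponent less than $n-3$.
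\end{abstract}

\maketitle

A manifold is \emph{topologically tame} if it is homeomorphic to the interior of a compact manifold. Marden \cite{ma} asked whether every complete hyperbolic $3$--manifold with finitely generated fundamental group has this property. Agol \cite{ag} and Calegari and Gabai \cite{cg} showed that it does. Soma \cite{so} shortened the proof by means of ruled wrappings, and Bowditch \cite{bow} treated pinched negative curvature in general.

In higher dimensions finite generation is not enough, because a finitely generated discrete group need not be finitely presented. This happens in $\mathbf{H}^4$ \cite{kp}, and in the product of two Schottky groups in $\mathrm{SL}_4(\R)$. A tame manifold has the homotopy type of a finite complex \cite{ks}, and for aspherical $3$--manifolds this condition is equivalent to finite generation of the fundamental group. So the natural general form of Marden's question is whether \emph{a locally symmetric manifold of finite homotopy type is topologically tame}. Our main result answers it in rank at least three, for all subgroups of lattices and for all manifolds of positive injectivity radius.

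\begin{theorem}\label{t_1}
Let $X$ be an irreducible symmetric space of noncompact type and of rank at least $3$, and $\Gamma$ a torsion-free discrete subgroup of $G=\mathrm{Isom}(X)^0$. Suppose that $M=\Gamma\backslash X$ satisfies one of the following conditions.
\begin{enumerate}[\rm (i)]
\item The injectivity radius of $M$ has a positive lower bound.
\item $\Gamma$ is contained in a lattice of $G$.
\end{enumerate}
Then $M$ is topologically tame if and only if it is homotopy equivalent to a finite complex.
\end{theorem}

Thus tameness depends only on $\Gamma$ as an abstract group. For example, it holds whenever $\Gamma$ is a finitely generated free group, a surface group, a torsion-free word hyperbolic group or a right-angled Artin group, however badly $\Gamma$ is distorted in the lattice. The closest earlier results known to us assume geometric control of the action. They concern arithmetic lattices (Borel--Serre \cite{bs}) and Anosov subgroups (Guichard--Kassel--Wienhard \cite{gkw}, Kapovich--Leeb \cite{kl}), which correspond to the geometrically finite case of Marden's question.

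The same topological criterion gives a result in negative curvature.

\begin{theorem}\label{t_2}
Let $M=\Gamma\backslash X$ be a complete Riemannian $n$--manifold, with universal covering $X$, whose injectivity radius has a positive lower bound. Suppose that one of the following conditions holds.
\begin{enumerate}[\rm (i)]
\item $X$ is the Cayley hyperbolic plane.
\item $n\geq 6$, the sectional curvature lies in $[-b^2,-1]$ for some $b\geq 1$, and $\delta(\Gamma)<n-3$.
\end{enumerate}
Then $M$ is topologically tame if and only if it is homotopy equivalent to a finite complex.
\end{theorem}

Here $\delta(\Gamma)$ is the \emph{critical exponent}, that is, the infimum of the $s>0$ for which $\sum_{\gamma\in\Gamma}e^{-s\,d(o,\gamma o)}$ converges. Liu and Wang \cite{lw} proved that finitely generated torsion-free discrete groups with $\delta(\Gamma)<1$ are geometrically finite. Theorem \ref{t_2} allows geometrically infinite groups.

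The main step for Theorem \ref{t_1} is Proposition \ref{p_fill}. In rank $r$, it fills any sphere of dimension at most $r-2$ lying far from an orbit of $\Gamma$ without coming near that orbit. The filling begins with a homotopy ruled by geodesic rays, whose end points lie in randomly chosen apartments of the Tits building. For $r\geq 3$ this controls the fundamental group at infinity of $M$, and Siebenmann's theorem \cite{si} applies. The idea of filling by random flats is due to Leuzinger and Young \cite{ly}, who used it to avoid the cusps of an arithmetic lattice. Here the set to be avoided is a neighborhood of an orbit, and the required estimate comes from property (T). For subgroups of lattices of $\Q$--rank at least $3$, one could use the simple connectivity of the Borel--Serre boundary instead, but a uniform lattice has no such boundary.

We do not settle the case of rank two, nor that of groups of higher rank which satisfy neither (i) nor (ii) of Theorem \ref{t_1}.

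\section{Weyl sectors which avoid an orbit}\label{S1}

Whenever a discrete group $\Gamma$ acts isometrically on a Hadamard manifold $X$, we fix a point $o\in X$ and set
$$O_R=\{x\in X;\ d(x,\Gamma o)\leq R\}.$$

In this section and the next, $X$ is an irreducible symmetric space of noncompact type, of dimension $n$ and rank $r\geq 2$. The group $G=\mathrm{Isom}(X)^0$ is simple, $K$ is the stabilizer of $o$, $\Gamma\subset G$ is torsion-free and discrete, and $M=\Gamma\backslash X$. The letters $C$ and $C_R$ denote positive constants which may change from line to line. They may depend on the groups under consideration, and $C_R$ also on $R$.

The visual boundary of $X$ carries the structure of a spherical building of dimension $r-1$, the Tits building; see \cite[Chapter II.10]{bh}. Let $\Ch$ be the set of its chambers. This is a compact homogeneous space of $G$. For $x\in X$, let $\nu_x$ be the probability measure on $\Ch$ invariant under the stabilizer of $x$. Let $\ap$ be a closed Weyl chamber. The rays from $x$ to the points of $c\in\Ch$ form a \emph{sector}, which has a canonical isometric parametrization $V_{x,c}\colon\ap\to X$. Both $\nu_x$ and $V_{x,c}$ are $G$--equivariant, and there is a constant $a>0$ such that
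\begin{equation}\label{e_move}
d(V_{x,c}(H),V_{y,c}(H))\leq d(x,y),\qquad \nu_x\leq e^{a\,d(x,y)}\nu_y .
\end{equation}
The first inequality holds because the distance between asymptotic rays is nonincreasing. For $H\in\ap$, set
$$p_R(x,H)=\nu_x\{c\in\Ch;\ V_{x,c}(H)\in O_R\}.$$
This function is $\Gamma$--invariant in $x$, and \eqref{e_move} gives
\begin{equation}\label{e_harnack}
p_R(x,H)\leq e^a\,p_{R+1}(y,H)\qquad\text{if } d(x,y)\leq 1.
\end{equation}

\begin{definition}
We say that $\Gamma$ is \emph{uniformly transient} if for any $R>0$ there exist $C_R,\varepsilon>0$ with $p_R(x,H)\leq C_Re^{-\varepsilon|H|}$ for all $x\in X$ and $H\in\ap$.
\end{definition}

This does not depend on the choice of $o$. To verify it, we use the quantitative form of property (T), due to Cowling \cite{cow}; see also Oh \cite{oh}. It says that there exist $C,\kappa>0$ such that
\begin{equation}\label{e_T}
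|\langle\pi(g)\phi,\psi\rangle|\leq Ce^{-\kappa\,d(o,go)}\|\phi\|\,\|\psi\|\qquad(g\in G)
\end{equation}
for any unitary representation $\pi$ of $G$ without nonzero invariant vectors and any $K$--fixed vectors $\phi,\psi$. Let $v(x)$ be the volume of the unit ball in $M$ centered at the image of $x$.

\begin{lemma}\label{l_thick}
If $M$ has infinite volume, then $p_R(x,H)\leq C_R\,v(x)^{-1/2}e^{-\kappa|H|}$. If moreover the injectivity radius of $M$ has a positive lower bound, then $\Gamma$ is uniformly transient.
\end{lemma}

\begin{proof}
The right regular representation $\pi$ on $L^2(\Gamma\backslash G)$ has no nonzero invariant vectors, and its space of $K$--fixed vectors is $L^2(M)$. Let $\phi$ be the characteristic function of $\Gamma\backslash O_{R+1}$, and $\psi$ that of the unit ball at the image of $x$. We have $p_{R+1}(go,H)=\int_K\phi(gk\exp H)\,dk$. By \eqref{e_harnack} and the $K$--invariance of $\psi$,
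$$v(x)\,p_R(x,H)\leq e^a\int_{\Gamma\backslash G}\psi(g)\,p_{R+1}(go,H)\,dg=e^a\langle\pi(\exp H)\phi,\psi\rangle .$$
Now apply \eqref{e_T}, noting that $\|\psi\|=v(x)^{1/2}$.
\end{proof}

The factor $v(x)^{-1/2}$ is unbounded in a cusp. For subgroups of a lattice we compensate for it by a second estimate, which improves with the depth of $x$.

Let $\Lambda$ be a nonuniform lattice of $G$. By the Arithmeticity Theorem \cite{mg}, there is an adjoint $\Q$--group $\mathbf{G}$ with $G=\mathbf{G}(\R)^0$ such that $\Lambda$ is an arithmetic subgroup of $\mathbf{G}(\Q)$. By a \emph{rational horospherical subgroup} we mean the group $U$ of real points of the unipotent radical of a proper parabolic $\Q$--subgroup. Then $\Lambda\cap U$ is a finitely generated lattice of $U$.

\begin{lemma}\label{l_cusp}
Suppose that $\Gamma\subset\Lambda$, and that $\Gamma\cap U$ has infinite index in $\Lambda\cap U$ for every rational horospherical subgroup $U$. Then $\Gamma$ is uniformly transient.
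\end{lemma}

\begin{proof}
Take $x\in X$ and set $t=d(x,\Lambda o)$. Let $m(x)\geq 1$ be the number of cosets $\Gamma u$ represented by elements $u\in\Lambda$ with $d(x,ux)\leq 1$. We first show that
\begin{equation}\label{e_sheets}
m(x)\geq C^{-1}e^{\beta t}
\end{equation}
for a constant $\beta>0$. We may assume that $t$ is large.

Fix a minimal parabolic $\Q$--subgroup, and let $A$ be the identity component of the group of real points of a maximal $\Q$--split torus in it. By reduction theory \cite[\S\S 13, 15]{bo}, for a suitable choice of $o$ we can write $x=\lambda f w\,\mathsf{a}\,o$. Here $\lambda\in\Lambda$, $f$ lies in a fixed finite subset of $\mathbf{G}(\Q)$, $w$ lies in a fixed compact subset of the minimal parabolic subgroup, and $\mathsf{a}\in A$ satisfies $\alpha(\mathsf{a})\geq C^{-1}$ for all simple $\Q$--roots $\alpha$. Since $t\leq d(o,\mathsf{a}o)+C$, some simple root satisfies $\alpha(\mathsf{a})\geq e^{\beta t}$, where $\beta>0$ is a constant.

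Let $U_\alpha$ be the unipotent radical of the standard maximal parabolic $\Q$--subgroup associated with $\alpha$. Each root of $U_\alpha$ involves $\alpha$ with a positive coefficient. Hence $\Ad(\mathsf{a}^{-1}w^{-1})$ has norm at most $Ce^{-\beta t}$ on the Lie algebra of $U_\alpha$. For each of the finitely many pairs $(f,\alpha)$, fix a finite generating set of $f^{-1}\Lambda f\cap U_\alpha$. Its elements move $w\mathsf{a}o$ by at most $Ce^{-\beta t}$. Conjugating by $\lambda f$, we obtain a rational horospherical subgroup $U$ and generators of $\Lambda\cap U$ which move $x$ by at most $Ce^{-\beta t}$. The Schreier graph of $(\Gamma\cap U)\backslash(\Lambda\cap U)$ is infinite and connected, so the words of length at most $L$ represent at least $L$ cosets. If $L=C^{-1}e^{\beta t}$, these words move $x$ by at most $1$. This proves \eqref{e_sheets}.

Take representatives $u_1,\dots,u_{m(x)}$ of these cosets with $d(x,u_ix)\leq 1$. By \eqref{e_harnack} and equivariance,
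$$p_R(x,H)\leq e^a p_{R+1}(u_ix,H)=e^a\,\nu_x\{c;\ V_{x,c}(H)\in u_i^{-1}O_{R+1}\}.$$
The subsets $u_i^{-1}\Gamma$ of $\Lambda$ are disjoint. So the number of the sets $u_i^{-1}O_{R+1}$ containing a given point is at most the number of $g\in\Lambda$ with $d(o,go)\leq 2R+2$. Summing over $i$, we obtain
\begin{equation}\label{e_deep}
p_R(x,H)\leq C_R/m(x)\leq C_Re^{-\beta t}.
\end{equation}

On the other hand, the unit ball at $x$ is mapped to $M$ with multiplicity at most $\#\{g\in\Lambda;\ d(o,go)\leq 2t+2\}$. This is at most $Ce^{2\beta' t}$ for a constant $\beta'>0$, and hence $v(x)^{-1/2}\leq Ce^{\beta' t}$. Since $\Gamma$ has infinite index in $\Lambda$, Lemma \ref{l_thick} gives
\begin{equation}\label{e_shallow}
p_R(x,H)\leq C_Re^{\beta' t-\kappa|H|}.
\end{equation}
The geometric mean of \eqref{e_deep} and \eqref{e_shallow}, with weights proportional to $\beta'$ and $\beta$, is the required inequality with $\varepsilon=\kappa\beta/(\beta+\beta')$.
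\end{proof}

We call a chamber $c$ \emph{escaping} if $V_{o,c}(\ap)\cap O_R$ is bounded for every $R$.

\begin{lemma}\label{l_sector}
Suppose that $\Gamma$ is uniformly transient.
\begin{enumerate}[\rm (i)]
\item For any $R$, the measure $\nu_x\{c;\ V_{x,c}(\ap)\cap O_R\neq\emptyset\}$ tends to $0$ as $d(x,\Gamma o)\to\infty$, uniformly in $x$.
\item $\nu_o$--almost every chamber is escaping.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a maximal $1$--separated subset of $\ap$. If $V_{x,c}(H)\in O_R$ for some $H$ with $|H|\geq T$, then $V_{x,c}(H')\in O_{R+1}$ for some $H'\in D$ with $|H'|\geq T-1$. The $\nu_x$--measure of the set of such $c$ is therefore at most
$$C_R\sum_{H'\in D,\ |H'|\geq T-1}e^{-\varepsilon|H'|}.$$
This bound does not depend on $x$, and it tends to $0$ as $T\to\infty$ since $D$ has polynomial growth. For (i), take $T=d(x,\Gamma o)-R$. For (ii), take $x=o$ and let $T\to\infty$ for each integer $R$.
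\end{proof}

\section{Ruled homotopies and random apartments}\label{S2}

The following condition makes sense for any discrete group of isometries of a Hadamard manifold.

\begin{definition}
We say that $\Gamma$ satisfies $(\mathrm{C}_k)$ if for any $R>0$ there exists $R'>R$ such that any continuous map from a finite simplicial complex of dimension at most $k$ to $X\setminus O_{R'}$ is null-homotopic in $X\setminus O_R$.
\end{definition}

We will use a version of the Solomon--Tits argument.

\begin{lemma}\label{l_ST}
A finite union $Y$ of apartments containing a common chamber is $(r-2)$--connected.
\end{lemma}

\begin{proof}
Let $\zeta$ be an interior point of the common chamber. In each of the apartments, the antipode of $\zeta$ lies in the interior of a chamber. Hence every point of the $(r-2)$--skeleton of $Y$ has Tits distance less than $\pi$ from $\zeta$. Since the building is a $\mathrm{CAT}(1)$--space, the geodesic from such a point to $\zeta$ is unique and varies continuously. It lies in $Y$ because apartments are convex. So the $(r-2)$--skeleton is null-homotopic in $Y$, and the lemma follows by cellular approximation.
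\end{proof}

Two opposite chambers $c,c'$ lie in a unique apartment $A(c,c')$. The chambers opposite to a given one have full measure, and the opposite pairs form a single open $G$--orbit in $\Ch\times\Ch$. For $w$ in the Weyl group $W$, let $\pi_w(c,c')$ be the chamber of $A(c,c')$ at Weyl distance $w$ from $c$. The map $\pi_w$ is an equivariant map of homogeneous spaces, and hence a submersion. In particular, the preimage of a null set is null. Define finite measures on $\Ch$ by
$$\mu_0^x=\nu_x,\qquad \mu_{j+1}^x=\sum_{w\in W}(\pi_w)_*(\nu_x\times\mu_j^x).$$
By induction, $\mu_j^x$ is absolutely continuous with respect to $\nu_x$, and
$$g_*\mu_j^x=\mu_j^{gx},\qquad \mu_j^x\leq e^{(j+1)a\,d(x,y)}\mu_j^y.$$
Since $G$ is transitive on $X$, the absolute continuity is uniform in $x$. That is, for each $j$,
\begin{equation}\label{e_ac}
\sup\{\mu_j^x(E);\ x\in X,\ \nu_x(E)\leq\theta\}\longrightarrow 0\qquad(\theta\to0).
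\end{equation}

\begin{prop}\label{p_fill}
If $\Gamma$ is uniformly transient, then it satisfies $(\mathrm{C}_{r-2})$.
\end{prop}

\begin{proof}
Let $Z$ be a maximal $1$--separated subset of $X$. By a \emph{cell} we mean a nonempty subset of $Z$ of diameter at most $3$ with at most $r-1$ points. There is a number $m$, depending only on $X$, such that each cell meets at most $m$ other cells.

Fix $R$. The number $R'$ will be chosen below, independently of the map to be filled. Let $L$ be a finite complex of dimension at most $r-2$, and $f\colon L\to X\setminus O_{R'}$ a continuous map. Subdivide $L$ so that the image of each simplex has diameter at most $1$. For each vertex $v$, choose $z(v)\in Z$ with $d(z(v),f(v))\leq 1$. The vertices of a simplex $s$ are then sent onto a cell $z(s)$. Let $\Sigma$ be the finite set of these cells. Any nonempty subset of a member of $\Sigma$ belongs to $\Sigma$. For each $\sigma\in\Sigma$, fix a point $z_\sigma\in\sigma$. Note that $d(z_\sigma,\Gamma o)>R'-1$.

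Choose chambers $c_\sigma$ $(\sigma\in\Sigma)$ and $c_*$ independently at random, with laws $\nu_{z_\sigma}$ and $\nu_o$. We define finite subcomplexes $Y_\sigma$ of the building by induction. If $\sigma$ is a single point, then $Y_\sigma$ is the closed chamber $c_\sigma$. Otherwise
$$Y_\sigma=\bigcup_{\tau}\ \bigcup_{c\subset Y_\tau}A(c_\sigma,c),$$
where $\tau$ runs over the subsets of $\sigma$ with one point fewer, and $c$ over the chambers of $Y_\tau$. Finally, let $Y_*$ be the union of the apartments $A(c_*,c)$ for all chambers $c$ of all $Y_\sigma$. These complexes are defined almost surely, since in each apartment used the first chamber is independent of the second. We have $Y_\tau\subset Y_\sigma\subset Y_*$ for $\tau\subset\sigma$. By Lemma \ref{l_ST}, all of these complexes are $(r-2)$--connected.

For $E\subset\Ch$, let $n_\sigma(E)$ be the expected number of chambers of $Y_\sigma$ which belong to $E$. If $\sigma$ is a point, then $n_\sigma=\nu_{z_\sigma}$. Otherwise, by independence,
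$$n_\sigma\leq\sum_\tau\sum_{w\in W}(\pi_w)_*(\nu_{z_\sigma}\times n_\tau).$$
It follows by induction that
\begin{equation}\label{e_int}
n_\sigma\leq C\mu^{z_\sigma}_{\#\sigma-1},
\end{equation}
where $C$ depends only on $X$. In the same way, the expected number of chambers of $Y_*$ in a given null set is zero. By Lemma \ref{l_sector}\,(ii), almost surely all chambers of $Y_*$ are escaping.

Let $B_\sigma$ be the event that $V_{z_\sigma,c}(\ap)$ meets $O_{R+2}$ for some chamber $c$ of $Y_\sigma$. By Lemma \ref{l_sector}\,(i), \eqref{e_ac} and \eqref{e_int}, we can choose $R'$, independently of $L$ and $f$, so that every $B_\sigma$ has probability at most $1/(e(m+1))$. The event $B_\sigma$ is determined by the $c_\tau$ with $\tau\subset\sigma$. So it is independent of the family of all $B_{\sigma'}$ with $\sigma'\cap\sigma=\emptyset$, and this family omits at most $m$ other events. These are the hypotheses of the Lov\'asz Local Lemma \cite[Corollary 5.1.2]{as}, which shows that with positive probability no $B_\sigma$ occurs. From now on we fix an outcome for which no $B_\sigma$ occurs and all chambers of $Y_*$ are escaping.

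By induction on skeleta, there is a continuous map $\xi\colon L\to Y_*$ with $\xi(s)\subset Y_{z(s)}$ for every simplex $s$. Let $\rho(x,\zeta,t)$ denote the point at distance $t$ from $x$ on the ray from $x$ to a boundary point $\zeta$. This is continuous in $(x,\zeta,t)$. Consider the ruled homotopy
$$f_t(y)=\rho(f(y),\xi(y),t)\qquad(y\in L,\ t\geq0).$$
If $y\in s$ and $\sigma=z(s)$, then $d(f(y),z_\sigma)\leq2$. Thus $f_t(y)$ is within distance $2$ of $\rho(z_\sigma,\xi(y),t)$. The latter point lies in $V_{z_\sigma,c}(\ap)$ for a chamber $c$ of $Y_\sigma$, and hence outside $O_{R+2}$. So the whole homotopy avoids $O_R$.

It remains to fill $f_t$ for large $t$. Since $Y_*$ is $(r-2)$--connected and $X$ is contractible, $\xi$ and $f$ extend to maps $\bar\xi\colon CL\to Y_*$ and $\bar f\colon CL\to X$ on the cone over $L$. Choose $\ell$ so that $\bar f(CL)$ lies in the ball of radius $\ell$ at $o$. Then $\bar f_t(y)=\rho(\bar f(y),\bar\xi(y),t)$ is within distance $\ell$ of $\rho(o,\bar\xi(y),t)$. As $Y_*$ consists of finitely many escaping chambers, this last point lies outside $O_{R+\ell}$ for all $y$ once $t$ is large enough. For such $t$, the map $\bar f_t$ is a null-homotopy of $f_t$ in $X\setminus O_R$.
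\end{proof}

\begin{remark}
The range $r-2$ cannot be improved. Let $G=\mathrm{PSL}_{r+1}(\R)$, and let $\Gamma$ be a torsion-free uniform lattice of the block diagonal subgroup with blocks of sizes $r$ and $1$. Then $\Gamma$ acts cocompactly on a totally geodesic submanifold of codimension $r$, so Lemma \ref{l_thick} applies. The normal $(r-1)$--spheres of this submanifold show that $(\mathrm{C}_{r-1})$ fails.
\end{remark}

The next consequence is not needed for tameness. Weaker gaps of this kind, also growing linearly with the rank, were obtained by Connell, McReynolds and Wang \cite{cmw2} by a different method.

\begin{cor}
If $\Gamma$ is uniformly transient, then its homological dimension is at most $n-r$.
\end{cor}

\begin{proof}
The singular chain complex $D_R=C_*(X,X\setminus O_R)$ is free over $\Z\Gamma$. By Proposition \ref{p_fill}, the map $D_{R'}\to D_R$ is zero on homology in degrees at most $r-1$. A composite of $r$ such maps is chain homotopic to zero in these degrees, as one sees by constructing the homotopy one degree at a time. Hence $H^j_c(M;A)=0$ for all $j\leq r-1$ and all local coefficients $A$. By Poincar\'e duality, $H_i(\Gamma;A)=0$ for $i>n-r$.
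\end{proof}

\section{Ends and collars}\label{S3}

We recall two results of high-dimensional topology. Let $M$ be a connected open smooth manifold with one end. Take a cofinal sequence $E_1\supset E_2\supset\cdots$ of connected neighborhoods of the end, with base points on a proper ray. Let $I_i$ be the image of $\pi_1(E_{i+1})$ in $\pi_1(E_i)$. The fundamental group at infinity is \emph{stable} if the sequence can be chosen so that all the maps $I_{i+1}\to I_i$ are isomorphisms. Their inverse limit is then denoted by $\pi_1^\infty(M)$. A \emph{$1$--neighborhood} of the end is a connected codimension zero submanifold $N$, closed as a subset, such that $M\setminus\Int N$ is compact, $\partial N$ is connected, and the maps $\pi_1(\partial N)\to\pi_1(N)\leftarrow\pi_1^\infty(M)$ are isomorphisms.

Siebenmann \cite{si} proved the following. Suppose that $\dim M\geq6$, and that the fundamental group at infinity is stable and finitely presented. Then there exist arbitrarily small $1$--neighborhoods of the end. If they have finite homotopy type, then $M$ is diffeomorphic to the interior of a compact manifold.

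Guilbault \cite{gu} proved that if $N$ is an open manifold of dimension at least $5$ and of finite homotopy type, then $N\times\R$ is topologically tame.

\begin{prop}\label{p_collar}
Let $X$ be a Hadamard manifold of dimension at least $6$, and $\Gamma$ a torsion-free discrete group of isometries satisfying $(\mathrm{C}_1)$. If $M=\Gamma\backslash X$ is noncompact and has finite homotopy type, then $M$ is diffeomorphic to the interior of a compact manifold.
\end{prop}

\begin{proof}
Choose $R_1<R_2<\cdots$ tending to infinity so that $(\mathrm{C}_1)$ holds with $(R,R')=(R_i,R_{i+1})$. The compact sets $K_i=\Gamma\backslash O_{R_i}$ exhaust $M$. Any two points of $X\setminus O_{R_{i+1}}$ are joined by a path in $X\setminus O_{R_i}$. So $M\setminus K_{i+1}$ lies in a single component $E_i$ of $M\setminus K_i$, and $M$ has one end. Applying the same fact to two lifts of a point of $E_{i+1}$, we see that $\varphi_i\colon\pi_1(E_i)\to\Gamma$ is surjective.

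A loop representing an element of $\ker\varphi_{i+1}$ lifts to a loop in $X\setminus O_{R_{i+1}}$. This lift is null-homotopic in $X\setminus O_{R_i}$, so the loop is trivial in $\pi_1(E_i)$. It follows that $\varphi_i$ maps $I_i$ isomorphically onto $\Gamma$. Thus the fundamental group at infinity is stable, and $\pi_1^\infty(M)\to\Gamma$ is an isomorphism. The group $\Gamma$ is finitely presented because $M$ has finite homotopy type.

Let $N$ be any $1$--neighborhood of the end, and triangulate the pair $(M,N)$. Since $\pi_1(N)\to\Gamma$ is an isomorphism, the preimage $\tilde N$ of $N$ in $X$ is its universal covering. In the exact sequence of free $\Z\Gamma$--complexes
$$0\longrightarrow C_*(\tilde N)\longrightarrow C_*(X)\longrightarrow C_*(X,\tilde N)\longrightarrow0,$$
the last complex is finitely generated, because $M\setminus\Int N$ is compact. The middle one is chain equivalent to a finitely generated free complex by hypothesis. Hence so is $C_*(\tilde N)$. As $\pi_1(N)$ is finitely presented, Wall's theorem \cite{wa} shows that $N$ has finite homotopy type. Siebenmann's theorem completes the proof.
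\end{proof}

\section{Proof of Theorem \ref{t_1}}\label{S4}

We have already noted that a tame manifold has finite homotopy type. Conversely, suppose that $M$ has finite homotopy type. Since $X$ is irreducible and $r\geq3$, we have $n\geq9$.

If $M$ has finite volume, then $\Gamma$ is arithmetic and $M$ is tame by \cite{bs}. So we assume that the volume is infinite. If $\Gamma$ is uniformly transient, then it satisfies $(\mathrm{C}_1)$ by Proposition \ref{p_fill}, and $M$ is tame by Proposition \ref{p_collar}. By Lemma \ref{l_thick}, this settles case (i). It also settles case (ii) for a uniform lattice, since the translation lengths of the elements of infinite order in such a lattice have a positive lower bound.

Let $\Gamma$ be contained in a nonuniform lattice $\Lambda\subset\mathbf{G}(\Q)$. By Lemma \ref{l_cusp}, it remains to treat the case in which $\Gamma$ contains a lattice of a rational horospherical subgroup $U$. Benoist and Miquel \cite{bm}, completing work of Oh and others, proved that in a simple real algebraic group of real rank at least $2$, a Zariski dense discrete subgroup which contains a lattice of a nontrivial horospherical subgroup is itself a lattice. So the Zariski closure $\mathbf{H}$ of $\Gamma$ is a proper $\Q$--subgroup of $\mathbf{G}$. Its real Lie algebra $\mathfrak{h}$ contains the Lie algebra $\mathfrak{u}$ of $U$.

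We claim that $\mathbf{H}$ is not reductive. Otherwise, by Mostow \cite{mo}, $\mathfrak{h}$ would be invariant under a Cartan involution $\theta$ of the Lie algebra $\mathfrak{g}$ of $G$. We have $\mathfrak{g}=\theta\mathfrak{u}\oplus\mathfrak{l}\oplus\mathfrak{u}$, where $\mathfrak{l}$ normalizes both $\mathfrak{u}$ and $\theta\mathfrak{u}$. Hence $\mathfrak{u}$ and $\theta\mathfrak{u}$ generate a nonzero ideal. Since $\mathfrak{g}$ is simple, we would have $\mathfrak{h}=\mathfrak{g}$, a contradiction.

Thus $\mathbf{H}$ normalizes a nontrivial unipotent $\Q$--subgroup. By Borel--Tits \cite[Proposition 3.1]{bt}, it lies in a proper parabolic $\Q$--subgroup $\mathbf{P}$. The group $P=\mathbf{P}(\R)\cap G$ acts transitively on $X$. Let $U_P$ be its unipotent radical, and $\chi(p)$ the absolute value of the determinant of $\Ad p$ on the Lie algebra of $U_P$. The character $\chi$ is trivial on the compact group $P\cap K$. It is also trivial on $\Gamma$, which normalizes the lattice $\Lambda\cap U_P$ of $U_P$. The center of a Levi subgroup containing $P\cap K$ has a one-parameter subgroup $\{a_t\}$ with $\chi(a_t)=e^t$. The map
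$$(\ker\chi)\,o\times\R\longrightarrow X,\qquad(po,t)\longmapsto p\,a_t\,o$$
is then a $\Gamma$--equivariant diffeomorphism. Hence $M$ is diffeomorphic to $N\times\R$, where $N=\Gamma\backslash(\ker\chi)o$ has dimension $n-1\geq8$ and finite homotopy type. If $N$ is closed, then $M$ is clearly tame. If $N$ is open, then $M$ is tame by Guilbault's theorem. \qed

\section{Proof of Theorem \ref{t_2}}\label{S5}

In this section $X$ and $\Gamma$ are as in Theorem \ref{t_2}, and the Cayley plane is normalized to have curvature in $[-4,-1]$. We will verify $(\mathrm{C}_1)$ by using a Poincar\'e series as a Morse function. The estimate of its Hessian is the one underlying the natural flow of Connell, McReynolds and Wang \cite{cmw1}. See also Kapovich \cite{ka}, and Fr\k{a}czyk and Lowe \cite{fl} for the Cayley plane. We need in addition that the series tends to zero at infinity, and this comes from the following uniform count.

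\begin{lemma}\label{l_count}
For any $q>\delta(\Gamma)$ there exists $C>0$ such that, for all $x\in X$ and $R\geq0$,
$$\#\{\gamma\in\Gamma;\ d(x,\gamma o)\leq R\}\leq C(R+1)^2e^{qR}.$$
\end{lemma}

\begin{proof}
Write $(y|z)_w$ for the Gromov product, and choose $\tau$ so that $(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\tau$ for all points of $X$. Set
$$P(w)=\sum_{\gamma\in\Gamma}e^{-q\,d(w,\gamma o)},\qquad c=2\tau+q^{-1}\log2,\qquad\ell=2+2c+2\tau.$$
For $y\in X$ and an integer $i\geq0$, let $W_i(y)$ be the set of points $w$ such that $i\leq d(y,w)<i+1$ and the maximum of $P$ on the segment $[y,w]$ is attained at $w$. We claim that $W_i(y)$ is covered by at most $2e^{q(i+1)}$ balls of radius $\ell$.

For $w\in W_i(y)$, set $S(w)=\{\gamma;\ (y|\gamma o)_w\leq c\}$. The terms with $\gamma\in S(w)$ make up at least half of $P(w)$. Indeed, suppose not. Then $d(w,y)>c$, and we may take $w'\in[w,y]$ with $d(w,w')=c$. For $\gamma\notin S(w)$ we have $(w'|\gamma o)_w\geq c-\tau$, that is, $d(w',\gamma o)\leq d(w,\gamma o)-c+2\tau$. This gives $P(w')>e^{q(c-2\tau)}P(w)/2=P(w)$, a contradiction.

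Since $P(w)\geq P(y)$, the triangle inequality now shows that the terms of $P(y)$ with $\gamma\in S(w)$ add up to at least $e^{-q(i+1)}P(y)/2$. If $w_1,w_2\in W_i(y)$ and $\gamma\in S(w_1)\cap S(w_2)$, then $(w_k|\gamma o)_y\geq i-c$ for $k=1,2$. Hence $(w_1|w_2)_y\geq i-c-\tau$, and $d(w_1,w_2)<\ell$. So an $\ell$--separated subset of $W_i(y)$ has at most $2e^{q(i+1)}$ points. This proves the claim.

For each $\gamma$ with $d(x,\gamma o)\leq R$, choose a point $w_\gamma$ maximizing $P$ on $[x,\gamma o]$. Then $w_\gamma\in W_i(x)$ and $\gamma^{-1}w_\gamma\in W_j(o)$ for some $i,j$ with $i+j\leq R$. Assign to $\gamma$ a pair of covering balls containing these two points. There are at most $C(R+1)^2e^{qR}$ possible pairs. If $\gamma$ and $\gamma'$ receive the same pair, then $\gamma\gamma'^{-1}$ moves $w_{\gamma'}$ by at most $4\ell$. The lower bounds on curvature and injectivity radius give a uniform bound on the number of such elements.
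\end{proof}

\begin{proof}[Proof of Theorem \ref{t_2}]
We may assume that $M$ is noncompact, so that it has infinite volume. By Proposition \ref{p_collar}, it suffices to prove $(\mathrm{C}_1)$. In case (i), Corlette's gap theorem \cite{co} gives $\delta(\Gamma)\leq16$, and we set $s=17$. In case (ii), we choose $s$ with $\delta(\Gamma)<s<n-3$. Consider the function on $M$ defined by
$$h(x)=\sum_{\gamma\in\Gamma}\bigl(\cosh d(x,\gamma o)\bigr)^{-s}.$$
By Lemma \ref{l_count} with $\delta(\Gamma)<q<s$, we have $h(x)\to0$ as $d(x,\Gamma o)\to\infty$.

Fix $\gamma$, and set $u=\cosh d(\cdot,\gamma o)$ and $T=\tanh^2d(\cdot,\gamma o)$. Then $|du|^2/u^2=T<1$, and
$$\Hess(u^{-s})=s\,u^{-s}\Bigl((s+1)\frac{du\otimes du}{u^2}-\frac{\Hess u}{u}\Bigr).$$
By Hessian comparison, the eigenvalues of $u^{-1}\Hess u$ are at least $1$ and are uniformly bounded above. In particular, the series for $h$ converges locally in the $C^2$ topology. Let $V$ be any tangent subspace of dimension $n-2$. In case (ii), the trace of $\Hess(u^{-s})$ on $V$ is at most
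$$s\,u^{-s}\bigl((s+1)T-(n-2)\bigr)<0.$$
In case (i), we have $\dim V=14$, and $u^{-1}\Hess u$ has the eigenvalues $1$ and $1+T$ with multiplicities $9$ and $7$. So the trace is at most
$$s\,u^{-s}\bigl(18T-(14+5T)\bigr)<0.$$
Thus in both cases $\Hess h$ has negative trace on every tangent subspace of dimension $n-2$.

After a small perturbation in the strong $C^2$ topology, we may assume that $h$ is a smooth positive Morse function which has this property and still tends to zero at infinity. Then $1/h$ is a proper Morse function on $M$, and each of its critical points has index at most $n-3$.

Given $R$, take a regular sublevel set $B$ of $1/h$ whose interior contains $\Gamma\backslash O_R$, and let $\tilde B$ be its preimage in $X$. The compact manifold $B$ is built from handles of index at most $n-3$. Dually, $X$ is obtained from $X\setminus\Int\tilde B$ by attaching handles of index at least $3$. It follows that $X\setminus\Int\tilde B$ is connected and simply connected. If $R'$ is so large that $\tilde B\subset O_{R'}$, then
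$$X\setminus O_{R'}\subset X\setminus\Int\tilde B\subset X\setminus O_R.$$
This proves $(\mathrm{C}_1)$.
\end{proof}

\end{document}
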